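\documentclass[11pt,a4paper,leqno]{article}
\usepackage{a4wide}
\usepackage{latexsym}
\usepackage{amsmath}
\usepackage{amssymb}
\newtheorem{defin}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{theo}{Theorem}
\newenvironment{proof}{\medskip\par\noindent{\bf Proof}}{\hfill $\Box$\medskip\par}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\epsilon}
\newcommand{\ka}{\kappa}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\im}{\mathrm{Im}\,}
\newcommand{\sech}{\mathrm{sech}\,}
\newcommand{\osc}{\mathrm{osc}\,}

\begin{document}
\title{On radiationless travelling kinks for the Frenkel--Kontorova chain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small \begin{center}{\bf Abstract}\end{center}
We ask which kinks can travel through the chain $\ddot u_n=u_{n+1}-2u_n+u_{n-1}-\ep^2\sin u_n$ without emitting radiation, when $\ep$ is small. For velocities $c_*<c<1$, where $c_*=0.217\ldots$, we prove that no $2\pi$-kink exists, whereas exact $2\pi N$-kinks exist at special velocities for every $N\geq2$. For slower velocities, outside a sequence tending to $0$, we exclude monotone $2\pi$-kinks. This establishes, near the continuum limit, the picture obtained numerically by Peyrard and Kruskal in 1984. Both statements rest on an asymptotic formula for the exponentially small wave train attached to a single kink. Its leading coefficient is the value, at the first root of the lattice symbol, of the solution of a convolution equation in the Borel plane. This equation preserves positivity, so the coefficient never vanishes.}

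\section{Introduction}

This work concerns the Frenkel--Kontorova chain
\begin{equation}
\ddot u_n=u_{n+1}-2u_n+u_{n-1}-\ep^2\sin u_n,\qquad n\in\mathbb{Z},
\end{equation}
where $\ep>0$ measures the discreteness. It is the basic model for a dislocation in a crystal, see \cite{bk}. A travelling wave $u_n(t)=u(n-ct)$ with velocity $0<c<1$ is a real $C^2$ solution of
\begin{equation}
\mathcal{D}u+\ep^2\sin u=0,\qquad \mathcal{D}u(x)=c^2u''(x)-u(x+1)+2u(x)-u(x-1). \label{tw}
\end{equation}
A solution with $u(-\infty)=0$ and $u(+\infty)=2\pi N$ is called a {\it kink of charge $N$}. No symmetry and no rate of decay are required. The symbol of $\mathcal D$ is
$$D(k)=4\sin^2(k/2)-c^2k^2=ak^2+O(k^4),\qquad a=1-c^2.$$
Keeping only $ak^2$ gives the sine-Gordon equation, which has the kink
$$u_0(x)=4\arctan e^{\ka x},\qquad \ka=\ep/\sqrt a,$$
of charge $1$, and no kink of higher charge.

The full symbol also has positive roots $k_1<\dots<k_J$, which are the wave numbers of the phonons that resonate with the kink. The first root is simple and lies in $(0,2\pi)$, and $D>0$ on $(0,k_1)$. The other roots are simple too, unless $c$ is a local maximum value of $|2\sin(k/2)/k|$ on $k>2\pi$. We call these velocities {\it exceptional}. They form a sequence decreasing to $0$, whose first term is $c_*=0.217\ldots$. For $c>c_*$ we have $J=1$.

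M. Peyrard and M. Kruskal \cite{pk} observed numerically that a kink of charge $1$ always radiates and slows down, while kinks of higher charge move freely at certain velocities. Later computations and formal arguments support this picture \cite{sze,ck,acr,ip}. To our knowledge, neither half of it has been proved for any value of $\ep$. We prove both halves for small $\ep$.\medskip

\noindent{\bf Main results} {\it Let $I\subset(0,1)$ be a compact interval without exceptional velocities.

Theorem 1 states that, for $\ep$ small enough and all $c\in I$, equation (\ref{tw}) has no monotone kink of charge $1$. If $I\subset(c_*,1)$, it has no kink of charge $1$ at all.

Theorem 2 states that, if $I\subset(c_*,1)$ has positive length and $N\geq2$, then for every sufficiently small $\ep$ there is a velocity $c\in I$ for which (\ref{tw}) has a kink of charge $N$. This kink reaches its limits exponentially fast. For $N=2$, the number of such velocities is at least a constant times $\ep^{-2}$.}\medskip

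Behind both theorems lies a wave train of amplitude $(\Lambda(c)+o(1))e^{-\pi k_1/2\ka}$ carried by a single kink, where
\begin{equation}
\Lambda(c)=\frac{8\pi a\,G(k_1)}{|D'(k_1)|} \label{Lambda}
\end{equation}
and $G(\tau)=\tau+O(\tau^3)$ solves the convolution equation
\begin{equation}
\tau G(\tau)=\int_0^\tau w(t)G(\tau-t)\,dt,\qquad D(\tau)w(\tau)=2a\tau G(\tau),\qquad 0<\tau<k_1. \label{borel}
\end{equation}
The decisive fact is that $\Lambda(c)>0$ for every $c$. We do not treat large $\ep$, exceptional velocities, or non-monotone kinks with $c<c_*$.\medskip

We now recall the rigorous work closest to ours. G. Iooss and K. Kirchg\"assner \cite{ik} constructed small travelling waves by a centre manifold reduction. G. Iooss and D. Pelinovsky \cite{ip} derived a fourth order normal form for kinks near $c=1$ and explored it numerically. C.-F. Kreiner and J. Zimmer \cite{kz} obtained supersonic waves joining maxima of the sine potential. For potentials that are close to piecewise quadratic ones, B. Buffoni, H. Schwetlick and J. Zimmer \cite{bsz1,bsz2} constructed subsonic transition waves with oscillating tails. Exact kinks are also known for specially designed potentials \cite{fzk}. For discrete $\phi^4$ models, O. Oxtoby, D. Pelinovsky and I. Barashenkov \cite{opb} expressed the radiation through a Borel--Laplace transform and evaluated the resulting constant numerically. Exponentially small obstructions have been studied in other equations in \cite{lo,sun,ggsz}.\medskip

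Our use of a convolution equation in the Borel plane draws on the paper \cite{lm} of A. Lastra and S. Malek on singularly perturbed nonlinear Cauchy problems. They pass by Fourier and Borel transforms to a convolution equation whose leading coefficient is the symbol of the linear part. They solve it by contraction, with weights that depend on the small parameter, along rays avoiding the roots of the symbol. The solutions attached to neighbouring rays then differ by an exponentially small quantity, which they bound from above.

In our problem, a root of the symbol lies on the ray of integration. The two solutions to be compared are the wave at rest at $-\infty$ and the wave at rest at $+\infty$. A kink exists only if they coincide, so their difference has to be bounded from below. We first solve an auxiliary problem, in which a forcing term cancels each resonance, in a space of holomorphic functions whose weight depends on $\ep$. Near the complex singularity of $u_0$, its solution converges to a solution of an equation without parameter, whose Borel transform is (\ref{borel}). The size of the forcing is therefore governed by $G(k_1)$. A comparison on the real line transfers this information to (\ref{tw}). Finally, kinks of higher charge arise when the wave trains of successive steps cancel.

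Several other ingredients are borrowed. The forcing term adapts the devices of \cite{be,at}. Limit equations at complex singularities and their Borel transforms appear in \cite{gj,ay,to}, and sign arguments for the corresponding constants in \cite{su,to}. The reduction of Section 5 is a global form of those in \cite{ik,fs}. The production of multi-hump orbits by a rapidly turning phase is due to \cite{mho}, see also \cite{jbl,bgp}.\medskip

\noindent The paper is organized as follows.\\
In Section 2, we split the operator $\mathcal D$ and estimate its parts on weighted Banach spaces.\\
In Section 3, we derive the convolution equation (\ref{borel}) and prove the positivity of $G$.\\
In Section 4, we solve the auxiliary problem and compute the forcing.\\
In Section 5, we reduce (\ref{tw}) to an ordinary differential equation and prove Theorem 1.\\
In Section 6, we follow the wave train from one step to the next and prove Theorem 2.

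\section{Banach spaces of holomorphic functions with parameter dependent weights}

From now on, $c$ ranges over a compact interval $I$ without exceptional velocities, so that $J$ is constant. We write $A\lesssim B$ when $A\leq CB$ with $C$ independent of $\ep$ and $c$, and $A\asymp B$ when $A\lesssim B\lesssim A$. The symbols $O$ and $o$ refer to $\ep\to0$, uniformly on $I$, unless another variable is indicated. We set $\gamma_j=-2k_j/D'(k_j)$ and note that $\gamma_1>0$.

\begin{lemma}
There are $\eta>0$ and a real even Lipschitz function $M$, with $|M(x)|+|M'(x)|\lesssim e^{-4\eta|x|}$, such that
\begin{equation}
\frac1{D(k)}=\frac1{ak^2}-\sum_{j=1}^J\frac{\gamma_j}{k^2-k_j^2}+\int_\R M(x)e^{-ikx}dx. \label{pf}
\end{equation}
Consider the system
\begin{equation}
u=p+\sum_jq_j-\ep^2M*S,\qquad p''=\ka^2S,\qquad q_j''+k_j^2q_j=-\gamma_j\ep^2S-f_j, \label{sys}
\end{equation}
where $S=\sin u$. Its solutions satisfy
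\begin{equation}
\mathcal Du+\ep^2S=\sum_j\nu_j*f_j \label{forced}
\end{equation}
for certain uniformly bounded measures $\nu_j$ on $[-1,1]$. Conversely, each solution of (\ref{tw}) with polynomial growth comes from a unique solution of (\ref{sys}) with all $f_j=0$.
\end{lemma}
\begin{proof}
For small $\eta$, all zeros of $D$ in $|\im k|\leq4\eta$ are real. After the polar parts are removed from $1/D$, what remains is holomorphic in this strip. It equals $C/(k^2+25\eta^2)+O(k^{-4})$ at infinity, for some $C$. Shifting the contour in the inverse Fourier integral gives $M$ and its bounds.

By the Paley--Wiener theorem, $D(k)/k^2$ and $D(k)/(k^2-k_j^2)$ are the Fourier transforms of measures $\nu_0$ and $\nu_j$ on $[-1,1]$. Thus $\mathcal Dp=-\nu_0*p''$ and $\mathcal Dq_j=-\nu_j*(q_j''+k_j^2q_j)$, and (\ref{forced}) follows from (\ref{pf}).

Given a solution $u$ of (\ref{tw}), take any solutions $p,q_j$ of the differential equations in (\ref{sys}). Then $u-p-\sum q_j+\ep^2M*S$ is tempered and annihilated by $\mathcal D$. It is therefore a combination of $1$, $x$ and $e^{\pm ik_jx}$, which can be absorbed into $p$ and the $q_j$ in exactly one way.
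\end{proof}

The function $u_0$ is holomorphic in $|\im x|<\pi/2\ka$. Our weight measures the distance to its singularities, and leaves room for a wave train near the edges of the strip.

\begin{defin}
Let $\rho\geq1$ and $\sigma=\pi/(2\ka)-\rho$. On the strip $|\im x|\leq\sigma$ we put
$$d(x)=\min\Big(\frac1\ka,\Big|x-\frac{i\pi}{2\ka}\Big|,\Big|x+\frac{i\pi}{2\ka}\Big|\Big),\qquad
W(x)=\Big(\frac1{d(x)^2}+\frac{e^{k_1(|\im x|-\sigma)}}{\rho^2}\Big)e^{-\ka|\re x|/2}.$$
We denote by $F$ the Banach space of odd functions $h$, continuous on the strip, holomorphic inside and real on $\R$, for which $\|h\|=\sup|h|/W$ is finite. We also write $\|h\|'=\sup d^2|h|/W$.
\end{defin}

Until $\rho$ is fixed in Section 4, implied constants do not depend on $\rho$, and $\ep$ is small in terms of $\rho$. Then $d\geq\rho$ and $W\leq2\rho^{-2}$ on the strip, and $W\lesssim\ka^2e^{-\ka|x|/2}$ on $\R$. For $\re x\geq0$, $t\geq0$ and $n=2,3$, we have $d(x+t)^{-n}\lesssim\ka^n+(d(x)+t)^{-n}$. Consequently
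\begin{equation}
W(x+t)\leq W(x)e^{-\ka t/2},\qquad\int_0^\infty d(x+t)^{-n}e^{-\ka t/2}dt\lesssim d(x)^{1-n}. \label{hor}
\end{equation}

\begin{lemma}
We have $\|\ep^2\sin u_0\|+\|\ep^2(\sin u_0)''\|'\lesssim1$ and $\ep^2|\cos u_0|\lesssim d^{-2}$. If $\|h\|,\|\tilde h\|\leq K\leq\rho^2$, then
\begin{align*}
\ep^2\|\sin(u_0+h)-\sin(u_0+\tilde h)\|'&\lesssim\|h-\tilde h\|,\\
\ep^2\|\sin(u_0+h)-\sin(u_0+\tilde h)-(h-\tilde h)\cos u_0\|'&\lesssim K\rho^{-2}\|h-\tilde h\|.
\end{align*}
\end{lemma}
\begin{proof}
The first bounds follow from $\sin u_0=-2\sinh\ka x/\cosh^2\ka x$, $\cos u_0=1-2\,\sech^2\ka x$ and $|\cosh\ka x|\gtrsim\ka d\,e^{\ka|\re x|}$. For the others, we use Taylor's formula, with $|h|,|\tilde h|\leq2K\rho^{-2}$ and $\ep^2(|\sin u_0|+|\cos u_0|)\lesssim d^{-2}$.
\end{proof}

We introduce the forcing profiles and the linearized sine-Gordon operator,
$$\chi_j(x)=\ka\sin(k_jx)\,\sech(\ka x/2),\qquad \mathcal LP=P''-\ka^2\cos u_0\,P.$$
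Note that $\int_\R\chi_j\sin k_jx\,dx=\pi+o(1)$.

\begin{prop}
Let $f\in F$.

\noindent{\bf i)} We have $\|M*f\|\lesssim\|f\|$.

\noindent{\bf ii)} Let $\mu=\int_\R f\sin k_jx\,dx\big/\int_\R\chi_j\sin k_jx\,dx$. The equation $q''+k_j^2q=f-\mu\chi_j$ has a solution $q\in F$, linear in $f$, and
$$\|q\|\lesssim\rho^{-1}\|f\|',\qquad|\mu|\lesssim\rho^{-3}e^{-k_j\sigma}\|f\|'.$$

\noindent{\bf iii)} The equation $\mathcal LP=f$ has a solution $P=\mathcal L^{-1}f\in F$, linear in $f$, and $\|P\|\lesssim\|f\|'$.
\end{prop}
\begin{proof}
Part i) follows from $W(x-t)\lesssim(1+|t|)^2e^{\ka|t|/2}W(x)$ for real $t$. For the other parts we may assume $\|f\|'=1$.

ii) We move the integral of $fe^{ik_jx}$ to the line $\im x=\sigma$ and apply (\ref{hor}). This gives the bound on $\mu$. The odd function $g=f-\mu\chi_j$ is orthogonal to $e^{\pm ik_jx}$ on $\R$, hence on every horizontal line of the strip. Therefore
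$$q(x):=\frac1{k_j}\int_0^\infty\sin(k_jt)\,g(x+t)\,dt=-\frac1{k_j}\int_{-\infty}^0\sin(k_jt)\,g(x+t)\,dt.$$
This function is odd and solves the equation. Let $\re x\geq0$. By (\ref{hor}), $f$ contributes $O(W/d)$ to the first integral. The term $\mu\chi_j$ contributes $O(\rho^{-3}e^{k_j(|\im x|-\sigma)}e^{-\ka\re x/2})$. Both are $O(W/\rho)$, because $k_j\geq k_1$.

iii) The functions $y_1=\sech\ka x$ and $y_2=\sinh\ka x+\ka x\,\sech\ka x$ solve $\mathcal Ly=0$ and have Wronskian $2\ka$. We define the odd solution $P$ by
\begin{equation}
2\ka P(x)=y_2(x)\int_{+\infty}^xy_1f-y_1(x)\int_0^xy_2f. \label{green}
\end{equation}
It suffices to estimate it for $\re x\geq0$ and $\im x\geq0$. The solution $y_3=y_2-\frac{i\pi}2y_1$ has a double zero at $i\pi/2\ka$. In this quadrant we thus have
$$|y_1|\lesssim(\ka d)^{-1}e^{-\ka\re x},\qquad|y_3|\lesssim(\ka d)^2e^{\ka\re x}.$$
We rewrite (\ref{green}) as
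$$2\ka P=y_3\int_{+\infty}^xy_1f-y_1\int_0^xy_3f-\frac{i\pi}2y_1\int_0^{+\infty}y_1f.$$
The first term is $O(\ka W)$, by (\ref{hor}) with $n=3$ along the horizontal ray. In the second, we integrate along the real axis up to $\re x$, and then vertically. On the vertical segment, the integral of $d^{-2}$ is $O(1/d(x))$. The second term is thus at most a constant times
$$\frac\ka d\Big(\ka+\frac1d+\frac{e^{k_1(\im x-\sigma)}}{\rho^2}\Big)e^{-\ka\re x/2}\lesssim\ka W.$$
The last integral is $O(\ka^3)$, so the third term is $O(\ka^2d^{-1}e^{-\ka\re x})=O(\ka W)$.
\end{proof}

\section{Laplace transform and a convolution equation in the Borel plane}

We recall some standard facts, see \cite[Chapter VIII]{sch}. A holomorphic function $f$ of polynomial growth on $\re s>\rho$ is the Laplace transform $\int\hat f(\tau)e^{-\tau s}d\tau$ of a unique distribution $\hat f$ supported in $[0,\infty)$. We call $\hat f$ its Borel transform. Products become convolutions, and $-\partial_s$ becomes multiplication by $\tau$. If $f=O(|s|^{-2})$, then $\hat f$ is the continuous function $\frac1{2\pi i}\int f(s)e^{\tau s}ds$, the integral being taken along any vertical line of the half-plane.

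\begin{prop}
Let $\varphi$ be holomorphic on $\re s>\rho$, with $|\varphi(s)|\leq C(|s|^{-2}+e^{-k_1\re s})$. Assume that $V=-2\log s+\varphi$ solves
\begin{equation}
-c^2V''(s)-V(s+i)+2V(s)-V(s-i)=2ae^{V(s)}. \label{inner}
\end{equation}
Let $G$ be the Borel transform of $e^V$. Then:

\noindent{\bf i)} $G$ is continuous, $G(\tau)=\tau+O(\tau^3)$ as $\tau\to0^+$, and $G$ solves (\ref{borel}).

\noindent{\bf ii)} No other continuous function on $[0,k_1]$ has these properties.

\noindent{\bf iii)} $G>0$ on $(0,k_1]$.
\end{prop}
\begin{proof}
i) The function $e^V=s^{-2}e^\varphi$ is $O(|s|^{-2})$, so $G$ is continuous. Inverting $s^{-2}(e^\varphi-1)$ along the line $\re s=1/\tau$ gives $G(\tau)-\tau=O(\tau^3)$.

The operator in (\ref{inner}) multiplies $e^{-\tau s}$ by $D(\tau)$. It sends $-2\log s$ to the Laplace transform of $2D(\tau)/\tau$. Hence $D\hat\varphi=2aG-2D/\tau$, the right side being extended by $0$ to $\tau<0$. The function $\psi=2aG/D-2/\tau$ is continuous on $[0,k_1)$ and is $O(\tau)$ at $0$. On $(-\infty,k_1)$, the difference $\hat\varphi-\psi$ is thus a combination $b_0\delta_0+b_1\delta_0'$ of the Dirac mass and its derivative. It follows that $\varphi(s)=b_0+b_1s+o(1)$ as $s\to+\infty$, so $b_0=b_1=0$.

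Consequently, the Borel transform of $-V'=2/s-\varphi'$ equals $2+\tau\psi=2a\tau G/D=w$ on $[0,k_1)$. The identity $(e^V)'=V'e^V$ now yields (\ref{borel}).

ii) Let $(\tilde G,\tilde w)$ be a second solution, and let $m=\sup_{0<\tau\leq t}|G-\tilde G|/\tau^3$. On $(0,t]$, as $t\to0$, we have $w=2+o(1)$, $\tilde G=(1+o(1))\tau$ and $|w-\tilde w|\leq(2+o(1))m\tau^2$. Subtracting the two equations gives
$$m\leq\Big(\frac24+\frac2{12}+o(1)\Big)m.$$
So $G=\tilde G$ on some interval $[0,t]$. On compact parts of $[t,k_1)$, the difference satisfies a regular Volterra inequality, and it vanishes by Gronwall's lemma.

iii) The functions $G$ and $w$ are real, by ii) applied to $\overline G$. Let $\tau_*\in(0,k_1]$ be maximal such that $G>0$ on $(0,\tau_*)$. On this interval $D>0$, hence $w>0$. Letting $\tau$ increase to $\tau_*$ in (\ref{borel}), Fatou's lemma gives
$$\tau_*G(\tau_*)\geq\int_0^{\tau_*}w(t)G(\tau_*-t)\,dt>0.$$
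Therefore $\tau_*=k_1$ and $G(k_1)>0$.
\end{proof}

The existence of such a function $\varphi$, and hence of $G$, is obtained in the proof of Proposition 4.

\section{Analytic solutions of an auxiliary problem with resonant forcing}

\begin{prop}
One can fix $\rho$ so that the following holds for all small $\ep$. There are $h\in F$ and real numbers $\mu_j$, with $\|h\|\lesssim1$ and $|\mu_j|\lesssim e^{-k_j\sigma}$, such that $u=u_0+h$ solves (\ref{sys}) with $f_j=\mu_j\chi_j$. The functions $p-u_0$ and $q_j$ belong to $F$, and
\begin{equation}
\mu_j\int_\R\chi_j\sin k_jx\,dx=-\gamma_j\ep^2\int_\R S\sin k_jx\,dx. \label{mu}
\end{equation}
\end{prop}
\begin{proof}
Let $\|h\|\leq K$ and $S=\sin(u_0+h)$. We apply Proposition 1 ii) to
$$f=\gamma_jk_j^{-2}\ep^2(\sin u_0)''-\gamma_j\ep^2(S-\sin u_0).$$
Let $\tilde q_j$ and $\mu_j$ be the result, and put $q_j=\tilde q_j-\gamma_jk_j^{-2}\ep^2\sin u_0$. Then $q_j$ solves the last equation of (\ref{sys}) with $f_j=\mu_j\chi_j$. Two integrations by parts give (\ref{mu}). We define
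$$Q=\sum_jq_j-\ep^2M*S,\qquad P=\ka^2\mathcal L^{-1}\big(Q\cos u_0+S-\sin u_0-h\cos u_0\big),$$
and $\mathcal H(h)=P+Q$.

By Lemma 2 and Proposition 1, there is a constant $C_0$, independent of $\rho$ and $K$, with $\|\mathcal H(0)\|\leq C_0$ and
$$\|\mathcal H(h)-\mathcal H(\tilde h)\|\leq C_0(\rho^{-1}+K\rho^{-2})\|h-\tilde h\|$$
on the ball of radius $K\leq\rho^2$. We take $K=2C_0$, and then $\rho$ so large that this Lipschitz constant is at most $1/2$. The map $\mathcal H$ is then a contraction of the ball. At its fixed point, $P''=\ka^2(S-\sin u_0)$. Since $u_0''=\ka^2\sin u_0$, the function $p=u_0+P$ satisfies $p''=\ka^2S$.
\end{proof}

From here on, $\rho$ is fixed and constants may depend on it.

\begin{prop}
The number $G(k_1)$ depends continuously on $c$, and
$$\mu_1\int_\R\chi_1\sin k_1x\,dx=\big(4\pi a\gamma_1G(k_1)+o(1)\big)e^{-\pi k_1/2\ka}.$$
\end{prop}
\begin{proof}
Consider any sequence of parameters $(\ep,c)$ tending to a point $(0,c_0)$. We use the variable $s$ defined by $x=i\pi/(2\ka)-is$. The upper edge of the strip becomes the line $\re s=\rho$. By Montel's theorem, along a subsequence, $-ih(x)$ converges locally uniformly on $\re s>\rho$ to a function $\varphi(s)$. The bound $\|h\|\lesssim1$ gives $|\varphi|\lesssim|s|^{-2}+e^{-k_1\re s}$.

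From $e^{iu_0/2}=-\tanh\ka x+i\,\sech\ka x$ we get $e^{-iu_0}=\coth^2(i\ka s/2)$. Thus $-iu$ converges, up to additive constants, to $V=-2\log s+\varphi$, and
$$\ep^2S\longrightarrow-2ia\,s^{-2}e^\varphi=-2ia\,e^V.$$
Moreover $|\mu_j\chi_j|\lesssim\ka$ on the whole strip. Passing to the limit in (\ref{forced}), we find that $V$ solves (\ref{inner}) for the velocity $c_0$. Hence Proposition 2 applies.

We now move the integral of $\ep^2Se^{ik_1x}$ from $\R$ to the line $\re s=\rho+1$. On this line, $\ep^2|S|\lesssim d^{-2}e^{-\ka|\re x|/2}\lesssim|s|^{-2}$. By dominated convergence,
$$e^{\pi k_1/2\ka}\int_\R\ep^2Se^{ik_1x}dx\longrightarrow-2ia\int_{\re s=\rho+1}e^{V(s)}e^{k_1s}\,\frac{ds}i=-4\pi ia\,G(k_1).$$
By Proposition 2 ii), the limit depends only on $c_0$. Since the sequence was arbitrary, the limit is continuous in $c_0$ and the convergence is uniform on $I$. We take imaginary parts and use (\ref{mu}).
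\end{proof}

\section{Non-existence of kinks of charge one}

\subsection{Reduction to an ordinary differential equation}

In this subsection and the next, a solution means a solution of (\ref{tw}) with polynomial growth. With the decomposition of Lemma 1, we attach to it
$$X=(p,p',q_1,q_1',\dots,q_J,q_J'),\qquad Z_j=q_j'+ik_jq_j.$$
Thus $Z_j'=ik_jZ_j-\gamma_j\ep^2S$. The constant solution $2\pi n$ corresponds to $e_n=(2\pi n,0,\dots,0)$. We write $|X|_*=\min_n|X-e_n|$. The letter $\delta$ in front of a quantity denotes the difference of its values for two solutions.

\begin{prop}
Let $\ep$ be small.

\noindent{\bf i)} The map $u\mapsto X(0)$ is a bijection from the set of solutions onto $\R^{2+2J}$, and
\begin{gather}
|\delta u(x+y)|\lesssim e^{\eta|y|}|\delta X(x)|, \label{lip}\\
\Big|\delta\Big(u-p-\sum q_j\Big)\Big|+\Big|\delta\Big(u-p-\sum q_j\Big)'\Big|\lesssim\ep^2|\delta X|. \label{loc}
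\end{gather}
If one of the two functions solves (\ref{sys}) with forcing terms $f_j$, then (\ref{lip}) holds with $|\delta X(x)|+\sum\|f_j\|_{L^1}$ in place of $|\delta X(x)|$.

\noindent{\bf ii)} The vector $X$ solves an autonomous Lipschitz differential equation, continuous in $c$ and invariant under translation by $e_1$. It has the form
\begin{equation}X'=\mathcal AX+\ep^2r(X),\qquad r(0)=0,\qquad|r(X)-r(Y)|\lesssim(|X|^2+|Y|^2)|X-Y|. \label{ode}
\end{equation}
The matrix $\mathcal A$ differs by $O(\ep^2)$ from that of the free system $p''=0$, $q_j''+k_j^2q_j=0$.

\noindent{\bf iii)} At either end of the real line, $u\to2\pi n$ if and only if $X\to e_n$.

\noindent{\bf iv)} There is a uniformly Lipschitz function $B$, with $|B(X)|\lesssim|X|_*^2$, such that
\begin{equation}
H=\frac a2p'^2-\sum_j\frac{|Z_j|^2}{2\gamma_j}-\ep^2(1-\cos u)+\ep^4B(X) \label{H}
\end{equation}
is constant along each solution. Its value is unchanged when $u(x)$ is replaced by $2\pi n\pm u(\pm x)$.
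\end{prop}
\begin{proof}
i) Integrating the differential equations in (\ref{sys}) from $0$, we obtain
$$u=UX(0)+\ep^2\mathcal K\sin u.$$
Here $UX(0)$ is the function $p+\sum q_j$ of the free system, and
$$\mathcal KS(y)=\int_0^y\Big(\frac{y-t}a-\sum_j\frac{\gamma_j}{k_j}\sin k_j(y-t)\Big)S(t)\,dt-M*S(y).$$
The operator $\mathcal K$ is bounded for the norms $\sup e^{-\eta|y|}|S|$ and $\sup e^{-3\eta|y|}|S|$. Since the sine is globally Lipschitz, the equation has a unique solution for the first norm. This solution has polynomial growth, because $\sin u$ is bounded, and it satisfies (\ref{lip}). Forcing terms add $O(\sum\|f_j\|_{L^1})$ to the right side of the equation. The bound (\ref{loc}) follows from (\ref{lip}) and the decay of $M$ and $M'$.

ii) By translation invariance, $S(x)$ is a Lipschitz function of $X(x)$, which gives the differential equation. We write
$$u=(1-\ep^2\mathcal K)^{-1}\big(UX(0)+\ep^2\mathcal K(\sin u-u)\big).$$
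The first term is linear in $X(0)$. For two initial values $X,Y$, the bound (\ref{lip}) gives
$$|\delta(\sin u-u)(y)|\lesssim e^{3\eta|y|}(|X|^2+|Y|^2)|X-Y|.$$
Using the second norm, we obtain (\ref{ode}).

iii) If $X\to e_n$, we use (\ref{lip}). If $u\to2\pi n$, then $S\to0$ and $p+\sum q_j\to2\pi n$. Hence $U(X(x)-e_n)\to0$ uniformly on $[-1,1]$. The functions $1,y,e^{\pm ik_jy}$ are linearly independent on this interval, so $X(x)\to e_n$.

iv) We set
$$B(X(x))=\frac12\int_\R M'(y)\int_0^yS(x+t)S(x+t-y)\,dt\,dy.$$
Since $M'$ is odd, the derivative of this expression is $-S\,(M*S)'$. We differentiate the first equation of (\ref{sys}), multiply by $\ep^2S$, and use the other equations. This gives $H'=0$. The bounds on $B$ follow from (\ref{lip}) and $|S|\leq1$. The symmetries are read from the formulas.
\end{proof}

On the level $H=0$, formulas (\ref{loc}) and (\ref{H}) give
\begin{equation}
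p'^2=4\ka^2\sin^2\frac p2+\sum_j\frac{|Z_j|^2}{a\gamma_j}+O\Big(\ep^2|X|_*\sum_j|Z_j|+\ep^4|X|_*^2\Big). \label{en}
\end{equation}
When $J=1$, both main terms are nonnegative, and the error is $O(\ep^3|X|_*^2+\ep|Z_1|^2)$. Since $|X|_*\asymp|\sin(p/2)|+|p'|+|Z_1|$, we then have
\begin{equation}
|p'|\asymp\ep|\sin(p/2)|+|Z_1|,\qquad|p'|\gtrsim\ep|X|_*\qquad(J=1,\ H=0). \label{cone}
\end{equation}
In particular, $p'$ never vanishes along a nonconstant solution of this kind.

\subsection{The wave train of a single kink}

\begin{lemma}
Let $u$ be a nonconstant solution with $u(-\infty)=0$. Assume either that $u$ is a monotone kink of charge $1$, or that $J=1$ and $p'>0$. Then $p$ takes the value $\pi$ exactly once. If this happens at $x=0$, then for $x\leq0$
\begin{gather}
0<p\leq\pi,\qquad|X|\lesssim p,\qquad\log\tan(p/4)=\ka x\,(1+O(\ep^2)), \label{out1}\\
|u-u_0|+|p-u_0|+\sum_j|Z_j|\lesssim\ep^2e^{\ka x/2}. \label{out2}
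\end{gather}
In the second case, $|Z_1|\lesssim\ep^2p$ on the whole line.
\end{lemma}
\begin{proof}
We have $X(-\infty)=0$, hence $H=0$. The function $\tilde Z_j=Z_j-\gamma_j\ep^2S/(ik_j)$ satisfies $|\tilde Z_j'-ik_j\tilde Z_j|\lesssim\ep^2|u'|$. Therefore
$$|Z_j(x)|\lesssim\ep^2\int_{-\infty}^x|u'|.$$
In the first case, the integral equals $u(x)$. In the second, (\ref{loc}) and (\ref{cone}) give $|u'|\lesssim p'$, so the integral is $O(p(x))$.

In both cases, $|Z_j|\lesssim\ep^2|X|$ on the maximal half-line on which $|p|\leq\pi$. There, (\ref{en}) gives $|X|\lesssim|p|$ and
$$|p'|=2\ka|\sin(p/2)|\,(1+O(\ep^2)),\qquad u=p\,(1+O(\ep^2)).$$
Since $X\neq0$, neither $p$ nor $p'$ vanishes there, and both are positive. So $p$ reaches $\pi$. Integration gives (\ref{out1}). Since $\log\tan(u_0/4)=\ka x$, we also get (\ref{out2}).

It remains to see that $p$ does not return to $\pi$ in the first case. Here $|Z_j|\lesssim\ep^2$ on $\R$. By (\ref{en}), $|X|_*$ is bounded, so $u-p=O(\ep^2)$, and $p'$ does not vanish while $|p-\pi|\leq1$. Thus $p$ increases up to $\pi+1$. Afterwards it stays above $\pi$, because $u$ is monotone.
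\end{proof}

\begin{prop}
For a solution as in Lemma 3, normalized by $p(0)=\pi$,
\begin{equation}
q_1(0)=-\tfrac12\big(\Lambda(c)+o(1)\big)e^{-\pi k_1/2\ka}. \label{alpha}
\end{equation}
\end{prop}
\begin{proof}
We take differences between $u$ and the auxiliary solution of Proposition 3. The latter satisfies $p(0)=\pi$ and $q_j(0)=0$, and is within $O(\ep^2e^{\ka x/2})$ of $u_0$ for $x\leq0$. We set
$$\|f\|_-=\sup_{x\leq0}e^{-\ka x/2}|f(x)|,\qquad m=\|\delta u\|_-+|\delta X(0)|,\qquad\mu=\sum_j|\mu_j|.$$
The number $m$ is finite by (\ref{out2}), and $\mu\lesssim e^{-\pi k_1/2\ka}$.

Since $\delta Z_j$ vanishes at $-\infty$,
\begin{equation}
\delta Z_j(x)=\int_{-\infty}^xe^{ik_j(x-y)}\big(\mu_j\chi_j-\gamma_j\ep^2\delta S\big)(y)\,dy. \label{dZ}
\end{equation}
Hence $\|\delta Z_j\|_-\lesssim\mu+\ep m$. For $y\geq0$, Proposition 5 i) gives $|\delta S(y)|\lesssim(m+\mu)e^{\eta y}$. It follows that $\|M*\delta S\|_-\lesssim m+\mu$, and so
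$$\|\delta u-\delta p\|_-\lesssim\mu+\ep m.$$
On $x\leq0$ we have $\delta S=\cos u_0\,\delta u+O(\ep^2|\delta u|)$. Thus
$$f:=\mathcal L\,\delta p=\ka^2(\delta S-\cos u_0\,\delta p)$$
satisfies $\|f\|_-\lesssim\ka^2(\mu+\ep m)$. The function $\delta p$ vanishes at $0$ and at $-\infty$. It is therefore given by (\ref{green}), with $-\infty$ in place of $+\infty$. This yields
$$\|\delta p\|_-+|\delta p'(0)|\lesssim\mu+\ep m.$$
Adding these bounds, we get $m\lesssim\mu+\ep m$, that is, $m\lesssim\mu$.

The imaginary part of (\ref{dZ}) at $x=0$ now reads
$$k_1q_1(0)=-\frac{\mu_1}2\int_\R\chi_1\sin k_1y\,dy+O(\ep\mu).$$
We conclude by Proposition 4, since $\gamma_1=2k_1/|D'(k_1)|$.
\end{proof}

We can now state the first main result.

\begin{theo}
Let $I\subset(0,1)$ be a compact interval without exceptional velocities. There is $\ep_0>0$ such that, for $0<\ep<\ep_0$ and $c\in I$, equation (\ref{tw}) has no monotone kink of charge $1$. If $I\subset(c_*,1)$, it has no kink of charge $1$.
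\end{theo}
\begin{proof}
Suppose that $u$ is such a kink. If $J=1$, then $p'$ does not vanish by (\ref{cone}), and it is positive because $p$ goes from $0$ to $2\pi$. So Lemma 3 applies in both cases, and we may assume $p(0)=\pi$.

The function $2\pi-u(-x)$ is a kink of the same kind. Its components are $2\pi-p(-x)$ and $-q_j(-x)$. Formula (\ref{alpha}) therefore holds both for $q_1(0)$ and for $-q_1(0)$. By Propositions 2 and 4, $\Lambda$ has a positive lower bound on $I$. For small $\ep$ both numbers are then negative, which is impossible.
\end{proof}

\section{Existence of kinks of higher charge}

\subsection{Passage near an equilibrium}

We now assume $I\subset(c_*,1)$ and write $k=k_1$, $q=q_1$. The reflection $u(x)\mapsto-u(-x)$ acts on the phase space by
$$\mathcal R(p,p',q,q')=(-p,p',-q,q').$$
The exponentials $e^{\lambda x}$ with $D(i\lambda)+\ep^2=0$ solve the linearization of (\ref{tw}). Hence the four eigenvalues of $\mathcal A$ are two real numbers $\pm\ka(1+O(\ep^2))$ and two imaginary numbers $\pm i\omega$, with $\omega=k+O(\ep^2)$.

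Let $Z$ be the complex linear form with $Z\circ\mathcal A=i\omega Z$ in which $q'$ has coefficient $1$. The eigenvalue $ik$ of the free system is simple, so $Z(X)=Z_1+O(\ep^2|X|)$. Since $\mathcal{AR}=-\mathcal{RA}$, we have $Z\circ\mathcal R=\overline Z$. In particular, for some $k'=k+O(\ep^2)$,
\begin{equation}
\im Z(X)=k'q\quad\mbox{if }p=0,\qquad Z(0,0,q,0)=ik'q. \label{imZ}
\end{equation}

The matrix $\mathcal A$ has one positive eigenvalue, the others have nonpositive real part, and the Lipschitz constant of $r$ vanishes at the origin. The usual Lyapunov--Perron contraction thus gives a one-dimensional unstable manifold, which depends continuously on $c$. It consists of two opposite orbits, on which $H=0$. Let $Y^-$ be the one with $p'>0$, normalized by $p(0)=\pi$, and let
$$Y^+(x)=e_1+\mathcal RY^-(-x).$$
The orbit $Y^+$ tends to $e_1$ at $+\infty$, and its first component stays below $2\pi$. Let $\alpha$ be the $q$-component of $Y^-(0)$, which is given by (\ref{alpha}). Then
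\begin{equation}
\zeta_1:=Z(Y^-(0)-Y^+(0))=2ik'\alpha,\qquad|\zeta_1|\asymp e^{-\pi k/2\ka}. \label{z1}
\end{equation}

\begin{lemma}
Fix $K>0$ and let $\ep$ be small. Let $X$ be an orbit with $H=0$ such that
$$p(0)=\pi,\qquad p'(0)>0,\qquad|Z_1(0)|\leq K\ep^2,\qquad X(0)\neq Y^+(0).$$
Put $\zeta=Z(X(0)-Y^+(0))$. Then $\zeta\neq0$, the function $p$ reaches $2\pi$ at a finite point $L>0$, and
\begin{gather}
Z(X(L)-e_1)=e^{i\omega L}\zeta\,(1+O(\ep)), \label{pass1}\\
\ka L=(1+O(\ep^{3/2}))\log\frac{8\ka\sqrt{a\gamma_1}}{|\zeta|}+o(1). \label{pass2}
\end{gather}
\end{lemma}
\begin{proof}
In this proof we subtract $e_1$ from $X$ and from $Y^+$, and call the results $X$ and $Y$. Let $-v$ and $-v_+$ be their first components, so that $v=2\pi-p$. By Lemma 3, for $x\geq0$,
\begin{equation}
\log\tan(v_+/4)=-\ka x(1+O(\ep^2)),\qquad e^{-1.1\ka x}\lesssim v_+\asymp|Y|\lesssim e^{-0.9\ka x}. \label{Y}
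\end{equation}

{\it Step 1: the initial point.} Both orbits have $H=0$, and $\delta p(0)=0$. At $x=0$, both have $p'\gtrsim\ep$ and $|Z_1|\lesssim\ep^2$. Subtracting the two identities (\ref{H}), we get
$$\ep|\delta p'(0)|\lesssim\ep^2|\delta Z_1(0)|+\ep^4|\delta p'(0)|.$$
Hence $|\delta p'(0)|\lesssim\ep|\delta Z_1(0)|$. It follows that $A:=|\zeta|\asymp|\delta Z_1(0)|$ and $0<A\lesssim\ep^2$.

{\it Step 2: along the kink.} Let $m=|\delta p|+|\delta p'|/\ka+|\delta Z_1|/k$. Since $|\delta S|\leq|\delta u|$, formulas (\ref{sys}) and (\ref{loc}) give $m'\leq(\ka+O(\ep^2))m$ almost everywhere. Thus $|X-Y|\lesssim Ae^{1.1\ka x}$ for $x\geq0$.

Define $\xi$ by $e^{-\ka\xi}=A^{0.4}$. On $[0,\xi]$, (\ref{Y}) shows that $|X-Y|\lesssim A^{0.12}v_+$. In particular, $v=(1+o(1))v_+$ and $|X|\lesssim e^{-0.9\ka x}$ there. By (\ref{ode}),
\begin{gather*}
|Z(X(\xi)-Y(\xi))-e^{i\omega\xi}\zeta|\lesssim\ep^2\int_0^\xi e^{-1.8\ka x}Ae^{1.1\ka x}dx\lesssim\ep A,\\
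|Z(Y(\xi))|\lesssim\ep^2\int_\xi^\infty e^{-2.7\ka x}dx\lesssim\ep A^{1.08}.
\end{gather*}
Therefore $Z(X(\xi))=e^{i\omega\xi}\zeta+O(\ep A)$.

{\it Step 3: near the equilibrium.} Consider $x\geq\xi$, as long as $v\geq0$ and $|Z(X)|\leq2A$. The function $v$ decreases, and (\ref{cone}) gives $|X|\lesssim v+A/\ep\lesssim A^{0.36}$. Using $\ep|X|\lesssim p'$, we get
$$\ep^2\int_\xi^x|X|^3\lesssim\ep A^{0.72}v(\xi)\lesssim\ep A^{1.08}.$$
By (\ref{ode}), $Z(X(x))=e^{i\omega x}\zeta+O(\ep A)$. So the condition $|Z(X)|\leq2A$ cannot fail first. Moreover $p'\gtrsim\ep|X|+|Z_1|\gtrsim A$. Hence $v$ vanishes at a finite point $L$, and (\ref{pass1}) holds.

{\it Step 4: the length of the passage.} On $[\xi,L]$ we have $|Z_1|=A(1+O(\ep))+O(\ep^2v)$. We insert this into (\ref{en}) and use $\ep^2vA\leq\ep^{7/2}v^2+\ep^{1/2}A^2$. With $\vartheta=A/(\ka\sqrt{a\gamma_1})$, we obtain
$$(v'/\ka)^2=v^2\big(1+O(\ep^{3/2}+v^2)\big)+\vartheta^2\big(1+O(\ep^{1/2})\big).$$
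Here $v(\xi)\to0$, and $v(\xi)/\vartheta\gtrsim\ep A^{-0.56}\to\infty$. Integration gives
$$\ka(L-\xi)=(1+O(\ep^{3/2}))\log(2v(\xi)/\vartheta)+o(1).$$
On the other hand, (\ref{Y}) gives $\ka\xi=(1+O(\ep^2))\log(4/v(\xi))+o(1)$. Both logarithms are positive, and the sum of the two formulas is (\ref{pass2}).
\end{proof}

\subsection{Construction of the kinks}

We put $\Theta(c)=(1-c^2)k_1(c)^2$. This function is strictly decreasing, because $c=2\sin(k_1/2)/k_1$ decreases with $k_1\in(0,2\pi)$. The second main result reads as follows.

\begin{theo}
Let $c_*<c'<c''<1$ and let $N\geq2$ be an integer. There is $\ep_0>0$ such that, for every $0<\ep<\ep_0$, equation (\ref{tw}) has a kink of charge $N$ for some $c\in[c',c'']$. After a translation, this kink satisfies $u(x)+u(-x)=2\pi N$, and it tends to its limits exponentially fast. For $N=2$, the number of such velocities is at least
$$\frac{\Theta(c')-\Theta(c'')+o(1)}{2\ep^2}.$$
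\end{theo}
\begin{proof}
We fix $\ep$, let $c$ vary in $I=[c',c'']$, and follow the orbit $X=Y^-$. Constants may depend on $N$. Let $x_j$ be the point where $p=j\pi$, when it exists. It depends continuously on $c$, since $p'>0$.

Suppose that $q(x_N)=0$. Then $X(x_N)$ is fixed by the map $X\mapsto e_N+\mathcal RX$. By uniqueness, $u(x_N+y)+u(x_N-y)=2\pi N$ for all $y$. Together with (\ref{out2}), this shows that $u$ is a kink as in the statement. It is thus enough to find an interval of velocities on which $x_N$ exists and $q(x_N)$ changes sign.

{\it Step 1: a recursion.} We set
\begin{gather*}
\zeta_n=Z\big(X(x_{2n-1})-e_{n-1}-Y^+(0)\big),\qquad\zeta_n^-=Z\big(X(x_{2n+1})-e_n-Y^-(0)\big),\\
z_n=\zeta_n/\zeta_1,\qquad L_n=x_{2n}-x_{2n-1},\qquad T_n=x_{2n+1}-x_{2n-1}.
\end{gather*}
By (\ref{z1}), $\zeta_{n+1}=\zeta_n^-+\zeta_1$.

Suppose that $x_{2n-1}$ exists, where $n\leq N$, and that
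\begin{equation}
\re z_n\geq3/4,\qquad|z_n|\leq2n-1. \label{range}
\end{equation}
This is true on all of $I$ for $n=1$. By Lemma 3, $|Z_1|\lesssim\ep^2$ as long as $p\leq(2N+1)\pi$. So Lemma 4 applies to $X(x_{2n-1}+x)-e_{n-1}$, and $x_{2n}$ exists. By (\ref{cone}), $x_{2n+1}$ exists as well.

Lemma 4 also applies to the reflected orbit $e_{n+1}+\mathcal RX(x_{2n+1}-x)$. This orbit differs from $Y^+$, because its first component reaches $2\pi$, at $x=T_n-L_n$. Its parameter $\zeta$ is $\overline{\zeta_n^-}$. The two applications of (\ref{pass1}) give
$$Z(X(x_{2n})-e_n)=e^{i\omega L_n}\zeta_n(1+o(1)),\qquad\zeta_n^-=e^{i\omega T_n}\zeta_n(1+o(1)).$$
Put $\phi_n=\omega T_n+\arg z_n$, where $|\arg z_n|<\pi/2$. With (\ref{imZ}) and (\ref{z1}), we obtain
\begin{align}
z_{n+1}&=1+|z_n|e^{i\phi_n}+o(1), \label{rec}\\
q(x_{2n})&=2\alpha|z_n|\big(\cos(\omega L_n+\arg z_n)+o(1)\big), \label{even}\\
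q(x_{2n+1})&=\alpha\big(1+2|z_n|\cos\phi_n+o(1)\big). \label{odd}
\end{align}

By (\ref{z1}), the logarithm in (\ref{pass2}) is $O(1/\ep)$ in both applications. The factor $1+O(\ep^{3/2})$ thus contributes only $o(1)$. We deduce
\begin{gather}
\omega L_1=\frac{\pi}{2\ep^2}\big(\Theta(c)+o(1)\big),\qquad\omega T_1=\frac\pi{\ep^2}\big(\Theta(c)+o(1)\big), \label{T1}\\
T_n=T_1-\frac2\ka\big(\log|z_n|+o(1)\big),\qquad2L_n=T_1-\frac2\ka\big(\log|z_n|+o(1)\big). \label{twist}
\end{gather}

{\it Step 2: charge two.} Recall that $\alpha<0$ on $I$. By (\ref{even}) with $n=1$, the sign of $q(x_2)$ alternates as $\omega L_1$ passes through consecutive multiples of $\pi$. The intermediate value theorem and (\ref{T1}) give the statement for $N=2$, including the count.

{\it Step 3: nested intervals.} We write $\osc$ for the difference between the maximum and the minimum of a function on an interval. We construct compact intervals $I_1\supset I_2\supset\dots\supset I_N$ such that, on $I_n$, condition (\ref{range}) holds and
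\begin{equation}
\osc(\omega T_n)\geq10\pi,\qquad\mbox{and also}\quad\osc(\omega L_n)\geq10\pi\quad\mbox{if }n\geq2. \label{osc}
\end{equation}
By (\ref{T1}), we can choose $I_1\subset I$ on which $\osc(\omega T_1)=10\pi$. Its length is $o(1)$, since $\Theta$ is strictly monotone. On $I_1$, the ratio $\omega/\ka$ therefore equals $(1+o(1))\Omega$ for a constant $\Omega\asymp1/\ep$.

Suppose that $I_n$ has been constructed. Then $\osc\phi_n\geq9\pi$ on $I_n$. We choose a compact subinterval $I_{n+1}$ that $\phi_n$ maps onto $[2\pi l,2\pi l+\pi/2]$, for some integer $l$. On $I_{n+1}$, both $\omega T_n$ and $\omega T_1$ have bounded oscillation. Since $\Omega\to\infty$, formula (\ref{twist}) forces $|z_n|=b+o(1)$ there, for a constant $b\in[3/4,2n-1]$. Thus (\ref{rec}) becomes
$$z_{n+1}=1+be^{i\phi_n}+o(1).$$
This proves (\ref{range}) for $n+1$ on $I_{n+1}$. Moreover, $|z_{n+1}|$ takes the values $1+b+o(1)$ and $(1+b^2)^{1/2}+o(1)$, whose ratio is bounded away from $1$. By (\ref{twist}), the oscillations of $\omega T_{n+1}$ and $\omega L_{n+1}$ are at least a positive multiple of $\Omega$. This gives (\ref{osc}) for $n+1$.

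{\it Step 4: conclusion.} If $N=2n$ with $n\geq2$, then $\omega L_n+\arg z_n$ varies by at least $9\pi$ on $I_n$. So $q(x_N)$ changes sign there, by (\ref{even}). If $N=2n+1$ with $n\geq1$, then $\cos\phi_n$ takes both values $\pm1$ on $I_n$, while $2|z_n|\geq3/2$. So $q(x_N)$ changes sign there, by (\ref{odd}).
\end{proof}

\begin{thebibliography}{99}
\bibitem{acr} A. A. Aigner, A. R. Champneys, V. M. Rothos, \emph{A new barrier to the existence of moving kinks in Frenkel--Kontorova lattices}, Physica D 186 (2003), 148--170.
\bibitem{ay} T. R. Akylas, T.-S. Yang, \emph{On short-scale oscillatory tails of long-wave disturbances}, Stud. Appl. Math. 94 (1995), 1--20.
\bibitem{at} C. J. Amick, J. F. Toland, \emph{Solitary waves with surface tension I: trajectories homoclinic to periodic orbits in four dimensions}, Arch. Rational Mech. Anal. 118 (1992), 37--69.
\bibitem{bgp} I. Baldom\'a, M. Guardia, D. E. Pelinovsky, \emph{On a countable sequence of homoclinic orbits arising near a saddle-center point}, Comm. Math. Phys. (2025).
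\bibitem{be} J. T. Beale, \emph{Exact solitary water waves with capillary ripples at infinity}, Comm. Pure Appl. Math. 44 (1991), 211--257.
\bibitem{bk} O. M. Braun, Yu. S. Kivshar, \emph{The Frenkel--Kontorova Model}, Springer, 2004.
\bibitem{bsz1} B. Buffoni, H. Schwetlick, J. Zimmer, \emph{Travelling waves for a Frenkel--Kontorova chain}, J. Differential Equations 263 (2017), 2317--2342.
\bibitem{bsz2} B. Buffoni, H. Schwetlick, J. Zimmer, \emph{Travelling heteroclinic waves in a Frenkel--Kontorova chain with anharmonic on-site potential}, J. Math. Pures Appl. 123 (2019), 1--40.
\bibitem{ck} A. R. Champneys, Yu. S. Kivshar, \emph{Origin of multikinks in dispersive nonlinear systems}, Phys. Rev. E 61 (2000), 2551--2554.
\bibitem{fs} G. Faye, A. Scheel, \emph{Center manifolds without a phase space}, Trans. Amer. Math. Soc. 370 (2018), 5843--5885.
\bibitem{fzk} S. Flach, Y. Zolotaryuk, K. Kladko, \emph{Moving lattice kinks and pulses: an inverse method}, Phys. Rev. E 59 (1999), 6105--6115.
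\bibitem{ggsz} O. M. L. Gomide, M. Guardia, T. M. Seara, C. Zeng, \emph{On small breathers of nonlinear Klein--Gordon equations via exponentially small homoclinic splitting}, Invent. Math. 240 (2025), 661--777.
\bibitem{gj} R. Grimshaw, N. Joshi, \emph{Weakly nonlocal solitary waves in a singularly perturbed Korteweg--de Vries equation}, SIAM J. Appl. Math. 55 (1995), 124--135.
\bibitem{ik} G. Iooss, K. Kirchg\"assner, \emph{Travelling waves in a chain of coupled nonlinear oscillators}, Comm. Math. Phys. 211 (2000), 439--464.
\bibitem{ip} G. Iooss, D. E. Pelinovsky, \emph{Normal form for travelling kinks in discrete Klein--Gordon lattices}, Physica D 216 (2006), 327--345.
\bibitem{jbl} T. J\'ez\'equel, P. Bernard, E. Lombardi, \emph{Homoclinic orbits with many loops near a $0^2i\omega$ resonant fixed point of Hamiltonian systems}, arXiv:1401.1509.
\bibitem{kz} C.-F. Kreiner, J. Zimmer, \emph{Heteroclinic travelling waves for the lattice sine-Gordon equation with linear pair interaction}, Discrete Contin. Dyn. Syst. 25 (2009), 915--931.
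\bibitem{lm} A. Lastra, S. Malek, \emph{On parametric Gevrey asymptotics for some nonlinear initial value Cauchy problems}, J. Differential Equations 259 (2015), 5220--5270.
\bibitem{lo} E. Lombardi, \emph{Oscillatory Integrals and Phenomena Beyond all Algebraic Orders}, Lecture Notes in Math. 1741, Springer, 2000.
\bibitem{mho} A. Mielke, P. Holmes, O. O'Reilly, \emph{Cascades of homoclinic orbits to, and chaos near, a Hamiltonian saddle-center}, J. Dynam. Differential Equations 4 (1992), 95--126.
\bibitem{opb} O. F. Oxtoby, D. E. Pelinovsky, I. V. Barashenkov, \emph{Travelling kinks in discrete $\phi^4$ models}, Nonlinearity 19 (2006), 217--235.
\bibitem{pk} M. Peyrard, M. D. Kruskal, \emph{Kink dynamics in the highly discrete sine-Gordon system}, Physica D 14 (1984), 88--102.
\bibitem{sze} A. V. Savin, Y. Zolotaryuk, J. C. Eilbeck, \emph{Moving kinks and nanopterons in the nonlinear Klein--Gordon lattice}, Physica D 138 (2000), 267--281.
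\bibitem{sch} L. Schwartz, \emph{Th\'eorie des distributions}, Hermann, 1966.
\bibitem{sun} S. M. Sun, \emph{Non-existence of truly solitary waves in water with small surface tension}, Proc. R. Soc. Lond. A 455 (1999), 2191--2228.
\bibitem{su} Yu. B. Suris, \emph{On the complex separatrices of some standard-like maps}, Nonlinearity 7 (1994), 1225--1236.
\bibitem{to} A. Tovbis, \emph{Breaking homoclinic connections for a singularly perturbed differential equation and the Stokes phenomenon}, Stud. Appl. Math. 104 (2000), 353--386.
\end{thebibliography}

\end{document}
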